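\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title{Convex 4-Polytopes of Unbounded Fatness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The fatness of a $4$-polytope is the ratio $(f_1+f_2)/(f_0+f_3)$ of its face numbers. The fattest polytopes in the literature are Ziegler's projected products of polygons, whose fatness approaches~$9$. In this paper, we show that fatness is unbounded. We deduce this from a construction of thickened polyhedral surfaces in convex position, in which the interior edges outnumber the vertices, faces and boundary edges by an arbitrarily large factor. As a consequence, the five known linear inequalities describe the closed cone spanned by the $f$-vectors of $4$-polytopes.
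\end{abstract}

\maketitle

\section{Introduction}

We prove that the number of faces of a convex $4$-polytope is not bounded by any linear function of its numbers of vertices and facets.

Let $f_i$ denote the number of $i$-dimensional faces of a polytope. The $f$-vectors of $3$-polytopes were determined by Steinitz~\cite{Ste06}. The $f$-vector of a $4$-polytope satisfies Euler's relation $f_0-f_1+f_2-f_3=0$ and
\begin{equation}\label{eqn:five}
f_0\ge5,\qquad f_3\ge5,\qquad f_1\ge2f_0,\qquad f_2\ge2f_3,\qquad 2f_1+2f_2\ge5f_0+5f_3-10;
\end{equation}
see~\cite{Bay87}. None of these conditions bounds from above the \emph{fatness} $(f_1+f_2)/(f_0+f_3)$, a parameter introduced by Eppstein, Kuperberg and Ziegler. Whether such a bound exists is the central question of~\cite{EKZ03} and~\cite{Zie02}. Erickson~\cite{Eri} attributes the problem to Kalai, Perles and Stanley.

Simple and simplicial polytopes have fatness less than~$3$. The neighborly cubical polytopes of Joswig and Ziegler~\cite{JZ00} approach~$5$, and polytopes of fatness above $5.048$ are obtained from hyperbolic geometry in~\cite{EKZ03}. Paffenholz~\cite{Paf06} reached $6-\eps$, and Ziegler~\cite{Zie04} reached $9-\eps$, which is the largest value in the literature. For strongly regular cell decompositions of the $3$-sphere, fatness is unbounded~\cite{EKZ03}. In~\cite{Hin25}, Hinman constructs arbitrarily fat spheres that are shellable and dual shellable, and conjectures that they are polytopal.

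Our main result settles the question for convex polytopes.

\begin{theorem}\label{thm:main}
There are convex $4$-polytopes of arbitrarily large fatness.
\end{theorem}

Ziegler showed in~\cite[Section~5]{Zie02} that this statement implies the following four-dimensional analogue of Steinitz's cone.

\begin{corollary}
The closed convex cone with apex $(5,10,10,5)$ spanned by the $f$-vectors of $4$-polytopes is defined by Euler's relation and the inequalities~\eqref{eqn:five}.
\end{corollary}

Indeed, four extreme rays of this cone come from cyclic polytopes, stacked polytopes and their duals, and Theorem~\ref{thm:main} supplies the fifth, in direction $(0,1,1,0)$. Since the number $f_{03}$ of vertex--facet incidences is at least $f_2$, the \emph{complexity} $(f_{03}-20)/(f_0+f_3-10)$ of~\cite{Zie02} is unbounded as well.

We first reduce Theorem~\ref{thm:main} to finding thickened surfaces with many interior edges. We then construct such surfaces recursively. Under duality, the boundary vertices of a surface become unfinished faces, and its boundary edges become rays. We take many copies of the dual surface, merge their unfinished faces into a negligible number of large faces, and end each ray at a new boundary vertex. Per copy, this turns all boundary edges into interior edges, while the total number of vertices, faces and boundary edges hardly changes. The main work is to leave the new boundary in a position that allows the step to be repeated; see Theorem~\ref{thm:step}.

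Several ingredients come from earlier work. Slicing a thickened surface so finely that everything else becomes negligible is the method used for spheres in~\cite{EKZ03}. Prisms over surfaces in $4$-polytopes, their duality, and the selection of faces by a congruence all appear in the work of R\"orig and Ziegler~\cite{RZ11}. Our insertions are a variant of deformed products~\cite{AZ99,Zie04}. Treating one face at a time while replicating the others follows the partite construction~\cite{NR89}, and the recursive use of flattened copies recalls~\cite{WS88}.

In Section~\ref{sec:prelim}, we define scaffolds, which encode thickened surfaces, and two notions that control their boundary. In Section~\ref{sec:relation}, we relate scaffolds to polytopes and derive Theorem~\ref{thm:main} from the recursive step. This step is carried out in Section~\ref{sec:construction}.

\section{Scaffolds, blocks and pin diagrams}\label{sec:prelim}

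\subsection{Scaffolds}

We use coordinates $(x,y,t)$ on $\R^3$ and call $x$ the \emph{abscissa}. The words ``left'' and ``right'' refer to $x$, and ``above'' refers to $y$. The \emph{span} of a segment is the closed interval of its abscissas.

\begin{definition}
A \emph{scaffold} consists of finitely many rods and plates. A \emph{rod} $v$ is a parametrized line $\ell_v(s)=p_v+sd_v$ in $\R^3$. A \emph{plate} $f$ is a pair $(U_f,\varphi_f)$ of affine functions on $\R^3$. The \emph{base points} $p_v$ are distinct, and so are the functions $U_f$. A plate $f$ \emph{wins} at a point if $U_f$ is maximal there among all plates. If $f$ wins at $p_v$, we say that $f$ \emph{carries} $v$, write $v\sim f$, and call $(v,f)$ an \emph{incidence}. We require that every plate carries a rod, and that for every rod $v$ there are numbers $u_v,\dot u_v$ with
\begin{equation}\label{eqn:scaffold}
U_f(\ell_v(s))=u_v+s\dot u_v,\qquad \varphi_f(\ell_v(s))=s\qquad\text{for all } f\sim v \text{ and } s\in\R.
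\end{equation}

A scaffold comes with distinguished hinges and links, such that every incidence belongs to at most two of them in total. A \emph{hinge} $\{v,w;f,g\}$ consists of two rods and two plates, where $v,w$ are exactly the rods carried by both $f$ and $g$, and $f,g$ are exactly the plates carrying both $v$ and $w$. A \emph{link} $\{v,w;f\}$ consists of two rods whose lines meet, and of a plate which is the only one carrying both.
\end{definition}

Rods, plates, hinges and links should be thought of as the vertices, faces, interior edges and boundary edges of a surface, with the face $f$ lying in the plane $\varphi_f=0$. We denote the numbers of rods, plates, incidences and hinges by $V$, $F$, $I$ and $E$, and we put $B=I-2E\ge0$.

By~\eqref{eqn:scaffold}, the two lines of a link meet in a single point, the \emph{apex}, which has the same non-zero parameter on both. We identify a rod with its base point when speaking of its position, and a link $\{v,w;f\}$ with the segment $p_vp_w$. Only $f$ wins in the relative interior of this segment. Hence two links with different plates and no common rod are disjoint.

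If we delete some rods with their hinges and links, and then all plates that carry no rod, we obtain a scaffold in which the remaining rods keep their incidences.

\subsection{Blocks and their duals}

\begin{definition}
A \emph{block} is a scaffold whose links form one or more disjoint paths, each with an even number of rods, and which satisfies the following conditions. The rods on the paths are called \emph{marked}.
\begin{enumerate}
\item[(B1)] The line of each marked rod $g$ lies in a plane $y=\theta_gx+\mathrm{const}$, and all other base points lie strictly above this plane.
\item[(B2)] The two lines of each link $e$ lie in a plane $y=\theta_ex+a_et+\mathrm{const}$, and all other base points lie strictly above this plane. The apex has positive parameter, and its abscissa is interior to the span of $e$.
\item[(B3)] If the span of $e$ lies strictly to the left of the span of $e'$, then $|a_e|>|a_{e'}|$.
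\end{enumerate}
\end{definition}

We denote by $M$ the number of marked rods, by $P$ the number of paths, and by $L=M-P$ the number of links. The \emph{defect} of the block is
\[
\Delta=(V-M)+F+B .
\]
Let $\dot x_g$ be the first coordinate of $d_g$. A marked rod $g$ is \emph{lower} if $\dot x_g>0$ and \emph{upper} if $\dot x_g<0$. By~(B2), the left rod of a link is lower and the right rod is upper. So there are $M/2$ rods of each kind, and exactly $P$ upper rods belong to only one link.

To describe the dual of a block, we associate with each rod $g$ two linear forms on $\R^4=\R^3\times\R$,
\[
G_g(q,q_0)=\langle q,p_g\rangle-q_0u_g,\qquad \Gamma_g(q,q_0)=\langle q,d_g\rangle-q_0\dot u_g .
\]
We say that $g$ \emph{wins} at a point of $\R^4$ if $G_g$ is maximal there. Put $N(\theta,a)=(\theta,-1,a,0)$. A link $e$ has \emph{type}~$1$ if $a_e<0$, and \emph{type}~$2$ if $a_e>0$. Note that $a_e\neq0$ by~(B1).

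\begin{lemma}\label{lem:dual}
Every block has the following properties.
\begin{enumerate}
\item[(i)] For a plate $k$, put $N_k=(\nabla U_k,1)$ and $\dot N_k=(\nabla\varphi_k,0)$. The points $N_k$ are distinct, and the winners at $N_k$ are the rods $g\sim k$. For these rods, $G_g(\dot N_k)$ is independent of $g$, $\Gamma_g(N_k)=0$ and $\Gamma_g(\dot N_k)=1$.
\item[(ii)] A marked rod $g$ is the only winner at $N_g=N(\theta_g,0)$, and $\Gamma_g(N(\theta,0))=\dot x_g(\theta-\theta_g)$.
\item[(iii)] Let $e$ be a link with lower rod $g$ and upper rod $h$. The winners at $N_e=N(\theta_e,a_e)$ are $g$ and $h$, and $\Gamma_g(N_e)=\Gamma_h(N_e)=0$. The form $\Gamma_g-\Gamma_h$ is a non-zero multiple of $G_g-G_h$. It vanishes at $N(\theta,0)$ for exactly one value $\theta=\beta_e$, and $\theta_g<\beta_e<\theta_h$.
\item[(iv)] Each rod has at most one link of each type. For $i=1,2$, the rods $g$ with a link of type $i$ can be given positive numbers $\alpha_i(g)$, strictly decreasing as $\theta_g$ increases, such that $\alpha_i(g)=|a_e|$ whenever $g$ is the lower rod of a link $e$ of type $i$.
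\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $G_g(N_k)=U_k(p_g)-u_g-U_k(0)\le-U_k(0)$, with equality exactly if $g\sim k$. In particular $N_k$ determines $U_k$. The other assertions follow from~\eqref{eqn:scaffold}, which gives $G_g(\dot N_k)=-\varphi_k(0)$.

Part (ii) and the first assertion of (iii) restate (B1) and (B2). If the apex of $e$ has parameter $s$, then $G_g+s\Gamma_g=G_h+s\Gamma_h$. By (B1), the marked rods project to vertices of a convex chain in the $(x,y)$-plane, with strictly supporting lines of slopes $\theta_g$. So $\theta_g$ increases strictly from left to right, and $\beta_e$, the slope of the chord from $g$ to $h$, lies between $\theta_g$ and $\theta_h$.

(iv) If $g$ belongs to $e$, then $g$ is the only winner on the segment $N_gN_e$, except at $N_e$. This segment lies on the line $\Gamma_g=0$ of the $(\theta,a)$-plane. Hence $g$ has at most one link on each side of the axis $a=0$.

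Now let $e,e'$ be links of the same type with lower rods $g,g'$, where $\theta_g<\theta_{g'}$. We claim that $|a_e|>|a_{e'}|$. If the spans are disjoint, this is (B3). Otherwise $\theta_g<\theta_{g'}<\theta_h$ for the upper rod $h$ of $e$. Then the segment $N_{g'}N_{e'}$ enters the triangle $N_gN_eN_h$ through its base. It misses the other two sides, on which $g'$ does not win, so it ends inside. This proves the claim. The values $\alpha_i$ at upper rods are obtained by strictly decreasing interpolation.
\end{proof}

\subsection{Pin diagrams}

The following planar notion records how the boundary of a scaffold is nested. A \emph{pin} is a point of the $(x,t)$-plane, together with a line through it on which $x$ is not constant. A \emph{link} between two pins is a segment, oriented from its \emph{tail} to its \emph{head}, such that the two lines meet in a single point whose abscissa is interior to the span. This point is again called the apex, and the side of the segment on which it lies is the \emph{inner side}.

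\begin{definition}
A \emph{pin diagram} consists of finitely many pins with distinct abscissas, and of links between them. The pins are partitioned into \emph{clusters}, which are the nodes of a rooted tree, and the following conditions hold.
\begin{enumerate}
\item[(D1)] All pins of a cluster $C$ have the same line $\ell_C$. If $C$ is not the root, each pin of $C$ is the head of exactly one link, whose tail lies in the parent of $C$. These are the \emph{links of $C$}, and there are no other links. The links with tails in a given cluster have strictly nested spans.
\item[(D2)] Each cluster $C$ has a \emph{forward} direction, left or right, opposite to that of its parent, and a closed interval $J_C$. The interior of $J_C$ contains the abscissas of $C$ and, forward of all of them, the pairwise disjoint intervals of the children of $C$.
\item[(D3)] For each non-root cluster $C$, the line $\ell_C$ strictly separates the tails of the links of $C$ from the pins in proper descendants of $C$.
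\item[(D4)] Each cluster $C$ with a parent $C'$ has a \emph{roof}. This is a segment that starts on $\ell_{C'}$ and ends on $\ell_C$ over the forward end of $J_C$. Its span is interior to the span of every link of $C$, and contains in its interior the abscissa of the apex $\ell_C\cap\ell_{C'}$ and the spans of all links of inner siblings of $C$. Every pin over the span of the roof lies strictly on the same side of the roof as the apex.
\end{enumerate}
Here siblings are ordered from \emph{outer} to \emph{inner} by the nesting of their links.
\end{definition}

The conditions persist if we delete a set of pins that contains the head of every link whose tail it contains.

\begin{lemma}\label{lem:pins}
In a pin diagram, every link $e$ has the following property:
\begin{equation}\label{eqn:inner}
\text{every pin over the interior of the span of $e$ lies strictly on the inner side of $e$.}
\end{equation}
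Conversely, let $C$ be a childless cluster consisting of one pin $w$, and suppose that {\rm(D1)} holds and that the link of $C$ satisfies~\eqref{eqn:inner}. Then $C$ has a roof for every sufficiently short interval $J_C$. Moreover, we may give $C$ a child consisting of any point close enough to $w$, forward of $w$, and separated from the tail by $\ell_C$.
\end{lemma}

\begin{proof}
Let $e$ be a link of $C$. A pin over the interior of its span lies on one of the two lines of $e$ forward of the respective end, or in a proper descendant of $C$, or over the roof. So \eqref{eqn:inner} follows from (D3) and (D4). For the converse, take the roof close to the link. For the last assertion, draw the line of the new pin through a point of $\ell_C$ slightly forward of $w$. The new link has no pin over the interior of its span, and the strict conditions satisfied by $w$ also hold for a nearby point.
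\end{proof}

\section{Relation between scaffolds and fat polytopes}\label{sec:relation}

\subsection{From scaffolds to polytopes}

\begin{proposition}\label{prop:polytope}
Given a scaffold with $E>B$, there are $4$-polytopes $Q_n$ such that, as $n\to\infty$,
\[
f_2(Q_n)\ge n(E-B),\qquad f_0(Q_n)+f_3(Q_n)\le n(V+F+10B)+O(1).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Prisms.} For small $\delta>0$, the segments
\[
\hat v=\{(\ell_v(s),u_v+s\dot u_v) : |s|\le2\delta\}\subset\R^4
\]
are disjoint. The graph of $U_f$ supports their convex hull $Q'$ in the face $\hat f=\operatorname{conv}\{\hat v: v\sim f\}$. All vertices of $\hat f$ lie on the two levels $\varphi_f=\pm2\delta$. Let $I_f$ and $E_f$ be the numbers of rods and hinges of $f$, and put $B_f=I_f-E_f\ge0$, so that $\sum_fB_f=B$.

Call $f$ \emph{good} if one of its incidences lies in two hinges $\{v,w;f,g\}$ and $\{v,w';f,g'\}$. Then $w\ne w'$ and $g\ne g'$. The face $\hat f\cap\hat g=\operatorname{conv}(\hat v\cup\hat w)$ has dimension at least $2$ and is properly contained in $\hat f$. So $\hat f$ is $3$-dimensional, and each hinge of $f$ gives a quadrilateral of $\hat f$ with an edge on each level. Each level has at most $I_f$ edges, and each $2$-face meeting both levels contains one of them. Therefore at most $2B_f$ such $2$-faces do not come from hinges. If $f$ is not good, then $2E_f\le I_f$, so $E_f\le B_f$. In particular, at least $E-B$ hinges have two good plates.

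For good $f$, the set $\hat f\cap\{|\varphi_f|\le\delta\}$ is a combinatorial prism, whose lateral edges are the middle halves of edges of $Q'$. These prisms are facets of their convex hull $Q$, which is a $4$-polytope. Distinct lateral edges are disjoint, and each is parametrized by $s\in[-\delta,\delta]$ through any of its functions $\varphi_f$. By the counts above, there are at most $V+2B$ lateral edges, at least $E-B$ lateral quadrilaterals lie in two prisms, and at most $2B$ lie in only one.

\emph{Step 2: The other facets.} A \emph{run} is a maximal sequence of consecutive facets around a lateral edge, none of which is one of our prisms. It is bounded by two unshared lateral quadrilaterals, so there are at most $2B$ runs. We treat the runs in turn. The normals of the facets around an edge are the cyclically ordered rays of a pointed $3$-dimensional cone. Hence there is a point, close to the midpoint of the edge, that is beyond the facets of the run and beneath all other facets. We add this point to $Q$. The prisms remain facets, and the run now consists of two pyramids over its bounding quadrilaterals.

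Each of these pyramids contains only one other lateral edge, so it is affected by at most one later step. Around the first edge, that step replaces it by a pyramid over the same quadrilateral and a tetrahedron with just one lateral edge. These are not changed again. In the end, every run has at most four facets, each of which is such a pyramid or tetrahedron.

\emph{Step 3: Slicing.} Put the origin in the interior of $Q$. On every lateral edge take the points $q$ with parameters $s_j=-\delta+2j\delta/n$, $0\le j\le n$, and set $\eta(q)=\delta^2-s_j^2$. Set $\eta=0$ at the other vertices of $Q$. Let $Q_n$ be the convex hull of all the points $q/(1-\eps\eta(q))$, for small $\eps>0$ depending on $n$. Its polar is given by the inequalities $\langle\,\cdot\,,q\rangle\le1-\eps\eta(q)$. Looking at these near each vertex of the polar of $Q$, we see that the facets of $Q_n$ correspond to the cells of the regular subdivisions of the facets of $Q$ given by the upper hull of $\eta$.

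On a prism, $\eta$ is a strictly concave function of $\varphi_f$, so the cells are $n$ slices. Each pyramid or tetrahedron in a run is also cut into $n$ cells, and the other facets are not subdivided. Thus $f_3(Q_n)\le n(F+8B)+O(1)$ and $f_0(Q_n)\le n(V+2B)+O(1)$. Each shared quadrilateral yields $n$ two-dimensional faces.
\end{proof}

\subsection{From pin diagrams to blocks}

\begin{proposition}\label{prop:lift}
For every pin diagram there is a convex piecewise linear function $\Psi(x)$, equal to an affine function $T_v(x)$ near the abscissa $x_v$ of each pin $v$, with the following properties.
\begin{enumerate}
\item[(i)] $\Psi(x_p)>T_v(x_p)$ for all pins $p\neq v$.
\item[(ii)] For each link $e=vw$, there is an affine function $A_e(x,t)$ that equals $T_v$ on the line of $v$ and $T_w$ on the line of $w$. Moreover, $\partial_tA_e\ne0$.
\item[(iii)] $\Psi(x_p)>A_e(p)$ for all pins $p\ne v,w$.
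\item[(iv)] $|\partial_tA_e|>|\partial_tA_{e'}|$ if the span of $e$ lies strictly to the left of the span of $e'$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $\Psi(x)=\sum_j\mu_j\max(x-b_j,0)$, where positive \emph{masses} $\mu_j$ are placed at points $b_j$ that are not abscissas of pins. If the apex of $e$ has abscissa $b$, then $A_e$ exists exactly when $T_v(b)=T_w(b)$. This means that $\sum\mu_j(b_j-b)=0$, the sum being over the span of $e$. We then call $e$ \emph{balanced}. In this case, $|\partial_tA_e|$ is the total mass in the span, divided by the absolute difference of the slopes of the two lines.

\emph{Step 1: An order on the clusters.} Let $K_C$ be the smallest interval containing $J_C$ and the spans of the links of $C$. Call $C$ \emph{heavier} than $D$ if $\min K_C<\min K_D$, and break ties arbitrarily. The parent and the outer siblings of a cluster are heavier than the cluster itself.

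If a link $e$ of $C$ lies strictly to the left of a link $e'$ of $D$, then $C$ is heavier than $D$. Indeed, all pins between $\min K_D$ and the left end of $e'$ lie in a single cluster, either $D$ or its parent. If $\min K_D\le\min K_C$, they would include both ends of $e$, which is impossible.

\emph{Step 2: The masses.} A \emph{slot} is the open interval between consecutive pins of a cluster. It \emph{belongs to} a child $C$ of this cluster if it lies between two tails of links of $C$. We first put a unit mass in each slot that belongs to no child. We then process the clusters from the lightest to the heaviest. For a cluster $C$, we put a mass $\mu_C$ at both ends of $J_C$, where $\mu_C$ is sufficiently large in terms of all earlier masses. If $C$ is not the root, we also put a mass at the start of its roof, and one in each slot that belongs to $C$.

The mass at the start of the roof is chosen to balance the innermost link of $C$. It is positive for large $\mu_C$, because the apex lies between the ends of the roof. Two consecutive links of $C$ differ by a slot between their heads, which already has positive mass, and by some slots between their tails, which belong to $C$ and are still empty. These lie on opposite sides of the common apex. So we can balance all links of $C$ with positive masses in the slots, and these masses do not depend on $\mu_C$.

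No mass placed for $C$ lies in the span of a link of a lighter cluster. To see this, suppose that such a mass lies in the span of a link of $D$. By (D2), the parent of $D$ is a proper ancestor of $C$. Let $\tilde C$ be its child on the way to $C$, possibly $C$ itself. The mass is not interior to the span of the roof of $\tilde C$, so $D$ is not an inner sibling of $\tilde C$ by (D4). Hence $D=C$ or $D$ is heavier than $C$.

Consequently, all links stay balanced, and (ii) holds. Part (iv) follows from Step~1, since $|\partial_tA_e|$ tends to infinity with $\mu_C$ for every link $e$ of $C$. Any two pins are separated by a slot or by an end of an interval, which gives (i).

\emph{Step 3: Proof of {\rm(iii)}.} Let $e$ have head $w\in C$ and tail $v\in C'$. There are four cases.

If $p\in C\cup C'$, then (iii) is an instance of (i).

Suppose that $p$ lies in a proper descendant of $C$. The function $A_e-T_w$ vanishes on $\ell_C$ and is positive at $v$, by (i). By (D3), we get $A_e(p)<T_w(x_p)<\Psi(x_p)$.

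Suppose that $x_p$ lies in the interval of an inner sibling of $C$. Then $\Psi(x_p)-A_e(p)$ depends only on the masses in the span of $e$, and is an affine function of $\mu_C$. Its leading coefficient is obtained from two balanced masses at the ends of the roof. For these two masses alone, $\Psi-A_e$ is affine over the span of the roof, vanishes on the roof, and is positive at the apex. By (D4) it is positive at $p$. So (iii) holds for large $\mu_C$.

Otherwise, $x_p$ is separated from the span of $e$ by an end of $J_D$, where $D$ is $C'$ or an outer sibling of $C$. A mass outside the span never decreases $\Psi(x_p)-A_e(p)$, and a separating mass increases it proportionally. Since $D$ is heavier than $C$, a large $\mu_D$ gives (iii).
\end{proof}

\begin{corollary}\label{cor:start}
For every even $M\ge2$, there is a block with $M$ marked rods, $P=1$ and $\Delta\le3M$.
\end{corollary}

\begin{proof}
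Starting from one link, Lemma~\ref{lem:pins} yields a pin diagram that is a path of $M$ one-pin clusters. Scale the parameters on the lines successively so that each apex has the same positive parameter on its two lines. Lift the line of each pin $v$ to the plane $y=T_v(x)$. For each link $e$, take a plate with $U=A_e(x,t)-y$, and with $\varphi$ the affine function of $(x,t)$ that equals the parameter on both lines. By Proposition~\ref{prop:lift}, this is a block with $V=M$, $F=M-1$, $I=2M-2$ and $E=0$.
\end{proof}

For the recursive step, we arrange several pin diagrams around a convex region. Given $m\ge1$, put $\lambda_i(x)=2ix-i^2$ and
\[
\Pi=\{(x,y,t): y\ge\lambda_i(x)\text{ for }1\le i\le2m\}.
\]
The relative interiors of the $2m$ facets of $\Pi$ are called \emph{sides}. We use $(x,t)$ as coordinates on their planes.

\begin{definition}
A scaffold is \emph{framed} if every rod either has its base point in the interior of $\Pi$, or has its base point on a side and its line in the plane of that side. On each side, the rods of the second kind must form a pin diagram, and the links of these diagrams must be the links of the scaffold. Moreover, every pin must be of one of three kinds:
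\begin{itemize}
\item a \emph{root}, which belongs to the root cluster and is carried by one plate;
\item a \emph{tip}, which forms a childless cluster by itself and is carried by one plate;
\item a \emph{joint}, which is carried by exactly two plates, and forms a hinge with them and an interior rod.
\end{itemize}
A pin is \emph{positive} if its parameter increases in the forward direction, and \emph{negative} otherwise.
\end{definition}

The apex of a link is forward of both ends. So both ends have the same sign, which is the sign of the parameter of the apex.

\begin{proposition}\label{prop:unfold}
Consider a framed scaffold without tips, in which all pins are positive. Then the pins can be perturbed, keeping all incidences, hinges and links, so that {\rm(B1)} holds for all pins, and {\rm(B2)} and {\rm(B3)} hold for all links.
\end{proposition}

\begin{proof}
Each pin $w$ lies in a plane $W_w$, different from the plane of its side, on which all plates carrying $w$ have the same functions $U$ and $\varphi$. For a root, any such plane through its line will do. For a joint with plates $f,g$, take the plane $U_f=U_g$. It contains both lines of the hinge, so $\varphi_f=\varphi_g$ on it. We may therefore replace $\ell_w$ by any nearby line in $W_w$, parametrized by $\varphi$.

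Fix the side $y=\lambda_i(x)$, take $\Psi$ from Proposition~\ref{prop:lift}, and put $\nu=(y-\lambda_i(x))/\delta_i$ for small $\delta_i>0$. We define new lines $\ell'_w$ down the tree. For a root, $\ell'_w=W_w\cap\{\nu=T_w(x)\}$. If $w$ is the head of a link with tail $v$, then $\ell'_w$ passes through the two points
\[
W_w\cap\ell'_v\qquad\text{and}\qquad W_w\cap\{\varphi=0\}\cap\{\nu=\Psi(x_w)\}.
\]
Both intersections are transversal, and linked lines still meet. Now let $\delta_i\to0$, and use the coordinates $(x,t,\nu)$. By induction and Proposition~\ref{prop:lift}(ii), $\ell'_w$ converges to the graph of $T_w$ over $\ell_w$. Hence the plane of a link $e$ converges to the graph of $A_e$, and $a_e/\delta_i\to\partial_tA_e$.

For small $\delta_i$, Proposition~\ref{prop:lift} thus gives (B1)--(B3) among the pins of this side. The planes in (B1) and (B2) tend to $y=\lambda_i(x)$, and all other base points lie strictly above that plane. Finally, (B3) holds between different sides if $\delta_1\gg\delta_2\gg\dots\gg\delta_{2m}$.
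\end{proof}

\subsection{Blocks and unbounded fatness}

We can now state the recursive step, which is proved in Section~\ref{sec:construction}.

\begin{theorem}\label{thm:step}
Let $R$ be a positive integer. Given a block with $P\le M/(16R)$, there is a block whose numbers $M',P',\Delta',E'$ satisfy
\[
\frac{P'}{M'}\le\frac{16}R,\qquad
\frac{\Delta'}{M'}\le\frac\Delta L+\frac{40}R,\qquad
\frac{E'}{M'}\ge\frac{E/L+1}{1+16/R}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We claim that for every integer $j\ge0$ there is a sequence of blocks with
\[
P/M\to0,\qquad\limsup\Delta/M\le3,\qquad\liminf E/M\ge j .
\]
For $j=0$, this is Corollary~\ref{cor:start}. To pass from $j$ to $j+1$, apply Theorem~\ref{thm:step} along the sequence with $R=\lfloor M/(16P)\rfloor\to\infty$, and note that $L/M\to1$.

Since $B\le\Delta$ and $V+F+10B\le M+10\Delta$, Proposition~\ref{prop:polytope} gives polytopes of fatness greater than $(j-4)/31$ for every $j\ge4$.
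\end{proof}

\section{Construction of blocks with many hinges}\label{sec:construction}

We fix $R$ and a block as in Theorem~\ref{thm:step}, and put $m=2^{R+2}$. From now on, $g$ and $h$ denote rods of this block and $k$ denotes its plates, while $v$ and $f$ refer to a framed scaffold under construction. The construction uses two operations:
\begin{description}
\item[Insertion] Each plate $f$ is replaced by plates $(f,g)$, and copies of the dual block are placed in some of the old plates.
\item[Selection] Rods are discarded according to a parity rule.
\end{description}
Plates are thus named by words in the rods of the block. A plate is \emph{long} if all letters of its word are marked. A word of marked letters is \emph{even} or \emph{odd} according to its number of upper letters.

\subsection{Gaps and rounds}

We give signs to the interior rods as well as the pins, in such a way that the two rods of a hinge have the same sign. A \emph{gap} is a pair of tips $z_1,z_2$ of one plate, with $z_1$ on the left, such that no other rod of this plate lies over the span of the segment $z_1z_2$. A framed scaffold is \emph{ready} if all rods are positive, only long plates carry tips, and the tips of each plate lie on different sides and are paired into gaps.

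We start with a single plate, given by $U=0$ and $\varphi=t$. On the $i$-th side, we place a root at $(x,t)=(i,0)$ and link it to a tip at $(i\pm\frac14,0)$, with apex $(i\pm\frac18,1)$. The plus sign is used for odd $i$. This scaffold is ready and has $m$ gaps. We then perform $R$ rounds.

A \emph{round} begins with the following preparation. For each gap $\gamma=(z_1,z_2)$ of a plate $f^\circ$, let $y=\lambda(x)$ be the line through the projections of its tips, let $x_\gamma$ be the midpoint of its span, and put
\[
\xi_\gamma=y-\lambda(x)-\tau\varphi_{f^\circ},\qquad\zeta_\gamma=x-x_\gamma .
\]
By convexity of $\Pi$, the function $\xi_\gamma$ is positive at all rods of $f^\circ$ other than $z_1,z_2$, hence also on the segments of its other gaps. For a large constant $\tau$, it vanishes on the line of the tail linked to $z_i$ at a point slightly forward of this tail. We redraw the line of $z_i$ through that point. By Lemma~\ref{lem:pins}, the scaffold is still framed. Now $\xi_\gamma$ vanishes on the lines of both tips.

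We then \emph{treat}, one after the other, all plates $f^\circ$ that have gaps at the start of the round. The treatment of $f^\circ$ consists of one insertion for each of its gaps, from left to right, followed by a selection. It is applied at once to all plates that descend from $f^\circ$. We write $\bar f$ for the plate at the start of the round from which $f$ descends.

Every rod made during the round will lie arbitrarily close to an initial rod, or to the segment of an initial gap. We take all these distances so small that the following strict conditions persist nearby: the signs of the functions $\xi_\gamma$ and $\zeta_\gamma$, the strict inequalities between the initial functions $U_{\bar f}$, and the inequalities between abscissas that define the gaps.

\subsection{Insertion}

Let $\gamma$ be the current gap of $f^\circ$, and write $\xi=\xi_\gamma$ and $\zeta=\zeta_\gamma$. Each long descendant $f$ of $f^\circ$ carries one copy of each tip of $\gamma$, lying on the line of that tip. We again call these copies $z_1,z_2$, and we denote the tails linked to them by $o_1,o_2$. These four pins have the same sign, and $f$ is called \emph{active} if they are positive. On the other long descendants, we slide $z_i$ slightly along its link towards $o_i$, keeping the apex, so that $\xi(z_i)>0$. For every plate $f$, put
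\[
\xi_f=\xi+K(U_{\bar f}-U_{f^\circ}),\qquad
\Theta_f=(\varphi_f/\eps,\,-\xi_f,\,\kappa\zeta,\,\kappa^2)\colon\R^3\to\R^4 .
\]
Here $K$ is chosen large, then $\kappa>0$ small, and finally $\eps>0$ small.

The restriction of $\Theta_f$ to the line of a rod $v$ is the same for all $f\sim v$. Indeed, either these plates have the same ancestor $\bar f$, or $\ell_v$ is the line of an initial rod carried by all their ancestors. Moreover, for large $K$ we have $\xi_f(p_v)>0$ whenever $v\sim f$, unless $v$ is one of the tips $z_1,z_2$ of an active plate. For rods of descendants of $f^\circ$, this holds because $\xi>0$. For the other rods, it holds because $U_{\bar f}>U_{f^\circ}$.

The new plates are the pairs $(f,g)$ in which $g$ is marked or $f$ is active, with
\[
U_{(f,g)}=U_f+\eps^2\,G_g\circ\Theta_f,\qquad\varphi_{(f,g)}=\Gamma_g\circ\Theta_f .
\]
The new rods are listed below. Each is parametrized by the function $\varphi$ of the plates named for it.
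\begin{enumerate}
\item[(R1)] Let $v$ be an old rod, other than a tip $z_i$ of an active plate. For each marked $g$, there is a \emph{copy} $(v,g)$ on the line of $v$, carried by the plates $(f,g)$ with $f\sim v$. It has the sign of $v$ if $g$ is lower, and the opposite sign if $g$ is upper. Hinges and links between copied rods are copied for each $g$.
\end{enumerate}
The other rods are made for each active plate $f$. Since $\xi$ vanishes at $z_1,z_2$ but not at $o_1$, and $\zeta(z_1)<0<\zeta(z_2)$, the map $\Theta_f$ is an affine isomorphism onto the hyperplane $q_0=\kappa^2$.
\begin{enumerate}
\item[(R2)] For each plate $k$ of the block, there is a positive rod $k^*$ with line $\Theta_f^{-1}(\kappa^2N_k+s\dot N_k)$, carried by the plates $(f,g)$ with $g\sim k$. Each hinge $\{g,h;k,k'\}$ of the block gives a hinge $\{k^*,k'^*;(f,g),(f,h)\}$.
\end{enumerate}
For each link $e=\{g,h;k\}$ of the block, of type $i$ and with $g$ lower, we put three pins on the side of $z_i$.
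\begin{enumerate}
\item[(R3)] There is a joint $e^*$, carried by $(f,g)$ and $(f,h)$, whose line is given by $\varphi_{(f,g)}=\varphi_{(f,h)}$. It is the head of a link with tail $(o_i,g)$, and it gives the hinge $\{k^*,e^*;(f,g),(f,h)\}$.
\item[(R4)] There is a tip, carried by $(f,h)$ and linked to the tail $(o_i,h)$, at the point where $\varphi_{(f,h)}=0$ and $\xi=\kappa|\zeta(z_i)|/\alpha_i(h)$.
\item[(R5)] There is a tip, carried by $(f,h)$ and linked to the tail $e^*$, on the segment from $e^*$ to $(o_i,h)$. It is chosen last, and sufficiently close to $e^*$.
\end{enumerate}
In (R4) and (R5), the line of the tip passes through a point on the line of the tail, slightly forward of the tail.

\begin{lemma}\label{lem:insertion}
An insertion produces a framed scaffold with the incidences, hinges, links and signs listed above. The pins {\rm(R3)} and {\rm(R5)} are positive, and the pins {\rm(R4)} are negative. Copies are arbitrarily close to their originals, the rods {\rm(R2)} to an interior point of the segment $z_1z_2$, and the pins {\rm(R3)--(R5)} to $z_i$.
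\end{lemma}

\begin{proof}
Limits are taken as $\eps\to0$ and then $\kappa\to0$.

\emph{Step 1: Positions.} By Lemma~\ref{lem:dual}(ii), the copy $(v,g)$ has its base point at $\ell_v(s)$, where
\begin{equation}\label{eqn:copy}
s/\eps\to\theta_g\,\xi_f(p_v).
\end{equation}
At this point, $\Theta_f/\xi_f\to N_g$. The derivative of the new parameter with respect to the old one is $\dot x_g/\eps+O(1)$, which agrees with the sign rule in (R1).

The rods $k^*$ tend to the point $\varphi_f=\xi=\zeta=0$ of the open segment $z_1z_2$. This point is interior to $\Pi$, because $z_1$ and $z_2$ lie on different sides.

On the side of $z_i$, the functions $X=\xi/\kappa$ and $Y=\varphi_f/(\eps\kappa)$ are affine coordinates with origin $z_i$. In these coordinates,
\[
\Theta_f/\kappa\to(Y,-X,\zeta(z_i),0).
\]
The limits of the equations $\varphi_{(f,g)}=0$ and $\varphi_{(f,h)}=0$ are independent, since $\theta_g\ne\theta_h$. As $\zeta(z_i)$ and $a_e$ have the same sign, we find that at the joint $e^*$,
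\begin{equation}\label{eqn:joint}
X\to|\zeta(z_i)|/\alpha_i(g),\qquad\Theta_f/\xi\to N_e .
\end{equation}
At the tip (R4) we have $X=|\zeta(z_i)|/\alpha_i(h)$. Since $\alpha_i(h)<|a_e|$, the limit of $\Theta_f/\xi$ there lies on the open segment $N_hN_e$, where only $h$ wins.

By Lemma~\ref{lem:dual}(iii), the line of $e^*$ meets the line of $o_i$ at a parameter $s$ with $s/\eps\to\beta_e\,\xi(o_i)$. By~\eqref{eqn:copy}, this apex lies between $(o_i,g)$ and $(o_i,h)$. Since $o_i$ is positive, the apex is slightly forward of $(o_i,g)$, so it lies over the interior of the span of the new link. It also follows that the line of $e^*$ separates $(o_i,g)$ from the tip (R5). Each new head has the sign of its tail, which gives the stated signs.

\emph{Step 2: Incidences.} As $\eps\to0$, we have $U_{(f,g)}\to U_f$. So only plates $(f,\cdot)$ with $f\sim v$ can win at a copy of $v$. Near the segment $z_1z_2$ of an active plate $f$, only the plates $(f,\cdot)$ can win. Among these candidates, the winners are determined by the forms $G_g$. Step~1 and Lemma~\ref{lem:dual} therefore give the incidences in (R1)--(R4), and the identities~\eqref{eqn:scaffold}. The tip (R5) lies between two points whose only common winner is $(f,h)$.

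The base points are distinct and every plate carries a rod. The functions $U_{(f,g)}$ are distinct for different $f$, by their limits. For fixed active $f$, they are distinct because $\Theta_f$ is onto the hyperplane $q_0=\kappa^2$. For any other fixed $f$, they win at different rods.

Copies of $v$ are carried only by plates with a fixed last letter, and the rods (R2)--(R5) only by plates with a fixed $f$. So the conditions on common rods and plates for the new hinges and links follow from those for the old scaffold and the block. An incidence $(k^*,(f,g))$ lies in as many hinges as $(g,k)$ lies in hinges and links. An incidence of $e^*$ lies in one hinge and one link. At a copy of $o_i$, at most one link replaces the old link to $z_i$. Thus we have a scaffold.

\emph{Step 3: Pin diagrams.} For each old cluster that is not a tip, the copies of its pins form a cluster with the same line, interval and roof. Every copy of a tip, and every pin (R3)--(R5), forms a cluster by itself. All new pins and links, apart from the links to the tips (R5), are close to the old pins and links that they replace. So the old clusters keep properties (D3) and (D4). We set the tips (R5) aside for the moment.

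We check that the links replacing one old link are strictly nested. If both ends are copied, then by~\eqref{eqn:copy} the parameters of both copies increase with $\theta_g$. The two ends have the same sign, so they move in opposite directions, and the spans are nested. Now consider the link from $o_i$ to $z_i$ on an active plate. As $\theta_g$ increases, the tail $(o_i,g)$ moves towards $z_i$. By~\eqref{eqn:joint} and (R4), its head has $X\to|\zeta(z_i)|/\alpha_i(g)$, whether $g$ is lower or upper. By Lemma~\ref{lem:dual}(iv), this value increases with $\theta_g$. As $\eps\to0$, the order of the abscissas is determined by $X$, which increases towards $o_i$. So these spans are nested too, and (D1) holds.

Next, consider a link that replaces an old link to a tip. We verify~\eqref{eqn:inner} for it. A pin over the interior of its span is of one of three kinds. If it is close to an old pin over the interior of the old span, it lies on the inner side by continuity. If it is a copy of the old tail, it lies forward on the line of the tail, hence on the inner side. Otherwise it is the head of a second link replacing the same old link. The second link is nested in the first, has its tail on the inner side, and is disjoint from the first because it has a different plate. So its head is on the inner side as well.

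By Lemma~\ref{lem:pins}, the new one-pin clusters can be given roofs, and disjoint short intervals inside the intervals of the old tips. By Step~1 and the last assertion of that lemma, we can then add the tips (R5).
\end{proof}

We call the set of rods (R2) and (R3) made for one active plate a \emph{replica}, and use the same word for its later copies. A replica has
\begin{equation}\label{eqn:replica}
F \text{ interior rods},\quad L\text{ joints},\quad I+2L\text{ incidences},\quad E+L\text{ hinges},
\end{equation}
and it accounts for $V-M$ plates that are not long. All its rods have the same sign.

\subsection{Selection}

Suppose that the insertions for all gaps $\gamma_1,\dots,\gamma_n$ of $f^\circ$ have been made. The \emph{selection} deletes all negative rods, and then all plates without rods. Let $\omega=M^n/2$ be the number of even words of length $n$. A rod present before the treatment, other than a tip of some $\gamma_j$, has a copy for each word of $n$ marked letters. This copy survives exactly if the word is even. So all earlier roots and replicas, and all plates not descending from $f^\circ$ together with their gaps, are reproduced $\omega$ times.

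\begin{lemma}\label{lem:selection}
After the selection and the deletion of some tips, the scaffold is ready. Each long descendant $f$ of $f^\circ$ present before the treatment gives rise to at least $\omega n/(2M)$ new replicas, and to at most $2\omega$ long plates, which have at least $\omega\bigl((1-4P/M)n-1\bigr)$ gaps in total.
\end{lemma}

\begin{proof}
The long plates arising from $f$ are among the $2\omega$ plates $(f,g_1,\dots,g_n)$. In the $j$-th insertion, the plate $(f,g_1,\dots,g_{j-1})$ is active exactly if the \emph{prefix} $g_1\cdots g_{j-1}$ is even. The replica made there has one copy for each \emph{suffix} $g_{j+1}\cdots g_n$. This copy and its tips (R5) survive exactly if the suffix is even, while the tips (R4) survive exactly if the suffix is odd. Let $c_f$ be the number of surviving replicas. At least half of the words of any length are even, so
\[
\frac{\omega n}{2M}=\frac{nM^{n-1}}4\le c_f\le nM^{n-1}=\frac{2\omega n}M .
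\]

Consider first the plates with an even word $g_1\cdots g_n$. If the prefix at $j$ is odd, the plate carries copies of both tips of $\gamma_j$. If the prefix is even and $g_j$ is upper, then the suffix is odd. The replica is then deleted, and the plate carries one tip (R4) for each link of $g_j$. In both cases the tips form a gap, unless $g_j$ is an upper rod with only one link after an even prefix. This exception occurs at most $c_fP$ times, since there are no more odd suffixes than even ones. If the prefix is even and $g_j$ is lower, then a replica survives and the plate has no tips at $j$. This occurs $c_fM/2$ times. So the even words have at least
\[
\omega n-c_fM/2-c_fP
\]
gaps in total.

Now consider a plate with an odd word. It carries no copies of the rods of $f$. It carries rods from the $j$-th insertion exactly if the prefix is even and $g_j$ is upper, in which case the suffix is even. Call such positions $j$ \emph{occupied}. The rods at an occupied position belong to a replica or are tips (R5). Such a tip lies between its joint and $o_i$. So the tip from a link of type $1$, if present, is the leftmost of these rods, and the tip from a link of type $2$ is the rightmost. Therefore, for two consecutive occupied positions, the right tip of the first and the left tip of the second form a gap, provided that both exist.

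Over all $\omega$ odd words, there are $c_fM/2$ occupied positions. Of these, $c_fP$ lack one tip, and the others have both. So the odd words have at least
\[
c_fM/2-\omega-c_fP
\]
gaps in total. The sum of the two bounds is $\omega(n-1)-2c_fP$, which is at least the stated number.

On each of these plates, there is at most one tip near each tip of $f$, so the tips lie on different sides. Deleting the unpaired tips makes the scaffold ready.
\end{proof}

\subsection{Counting}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Let $Z$ be the product of the numbers $\omega$ over all treatments made so far. Then there are $2mZ$ roots. We divide all counts by $Z$, so that a treatment does not change the normalized count of anything it merely reproduces. Let $\rho_r$ be the normalized number of gaps after $r$ rounds. By Lemma~\ref{lem:selection}, the normalized number of long plates is then at most $2^r$, and
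\[
\rho_0=m,\qquad\rho_{r+1}\ge(1-4P/M)\rho_r-2^r .
\]
By induction, $\rho_r\ge m(1-4rP/M)-2^r$. Since $P/M\le1/(16R)$ and $m=2^{R+2}$, we have $\rho_r\ge m/2$ for $r\le R$. Each round therefore adds at least $m/(4M)$ to the normalized number of replicas. If $c$ is the number of replicas after $R$ rounds, then $L\ge M/2$ gives
\begin{equation}\label{eqn:roots}
mZ\le 8cL/R .
\end{equation}

We now delete all tips and apply Proposition~\ref{prop:unfold}. Each of the $cL$ joints is the head of exactly one link, and each pin is the tail of at most one. So the pins form $2mZ$ paths starting at the roots, some of which may be single pins. From each path with an odd number of pins, we remove the last pin and its link, if any, and keep this pin in the scaffold as an unmarked rod. The result is a block with
\[
P'\le2mZ,\qquad cL\le M'\le cL+2mZ .
\]
By~\eqref{eqn:replica}, its other numbers satisfy
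\[
V'=c(F+L)+2mZ,\quad F'\le c(V-M)+2^RZ,\quad I'=c(I+2L)+2mZ,\quad E'=c(E+L).
\]
Hence
\[
\Delta'=(V'-M')+F'+(I'-2E')\le c\Delta+4mZ+2^RZ\le c\Delta+5mZ .
\]
The three inequalities of the theorem now follow from~\eqref{eqn:roots}.
\end{proof}

\subsection{Some remarks on the construction}

Every choice above is made in a non-empty open set, or is determined by rational operations. So the polytopes of Theorem~\ref{thm:main} can be taken with rational vertices.

The blocks grow extremely fast, and we have not estimated the fatness in terms of $f_0+f_3$. In the other direction, the incidence bound of Edelsbrunner and Sharir~\cite{ES91} shows that fatness is $O((f_0+f_3)^{1/3})$; see~\cite{Eri}. Our argument does not decide whether the particular spheres of~\cite{Hin25} are polytopal.

\end{document}
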